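\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mthm}{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\no}{\noindent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\crs}{cr}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Higher helicities and the $\Upsilon$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 57K18, 37C10; Secondary: 76W05}

\begin{abstract}
We construct a family of invariants $H_\phi$, $\phi>0$, of divergence-free vector fields on the $3$-sphere. Each of them bounds the energy from below and is continuous in the energy norm at generic fields. They converge to the helicity as $\phi\to0$, and any finitely many of them are independent of one another and of the helicity. This gives a hierarchy of higher helicities for which no invariant tubes or domains are needed. It follows that an $L^2$-open and dense set of fields of zero helicity cannot be relaxed to zero energy. The invariants are limits of the nonlinear part of the knot Floer invariant $\Upsilon$.
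\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\no This paper is about \emph{higher helicities}: invariants of a magnetic field that keep its energy away from zero when the helicity does not. Cohen, Komendarczyk and Shonkwiler \cite{CKS} wrote the Milnor invariants of homotopy Brunnian links as homotopy periods of a configuration space, and named this problem as a possible use for their formulas. The difficulty is that a general field has no closed flux tubes on which a link invariant could be evaluated. Our construction has two steps: (i) the field is replaced by a link with $N$ strands per unit of flux, and (ii) the invariant $\Upsilon(t)$ of this link is evaluated at a parameter $t$ of order $1/N$, and its linear part is subtracted. What remains converges as $N\to\infty$. The limit bounds the energy, is stable under perturbations of small energy, and refines the helicity.

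\subsection{Preliminaries}
Let $\X$ be the space of smooth divergence-free vector fields on the round $S^3$, and write $\iota_B\mathrm{vol}=\beta=d\alpha$ for $B\in\X$. A diffeomorphism $g$ acts on $\X$ by the rule that $g_*B$ has the same flux through $g(S)$ as $B$ has through $S$, for every cooriented surface $S$. When $g$ preserves volume, this is the transport of a field frozen into an incompressible fluid. The \emph{helicity}
\[
H(B)=\int_{S^3}\alpha\wedge d\alpha
\]
is invariant under orientation-preserving diffeomorphisms. Arnold \cite{Arn} identified it with the mean asymptotic linking number of the field lines and proved that $|H(B)|\le C\|B\|_2^2$. Thus the \emph{relaxed energy} $E(B)=\inf_g\|g_*B\|_2^2$ is positive whenever $H(B)\neq0$.

\begin{prob}[Arnold and Khesin {\cite[p.~176]{AK}}]\label{q:AK}
Is there a hierarchy of invariants, defined for generic divergence-free fields, that bound the energy from below when the helicity vanishes?
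\end{prob}

\no See \cite[Problem A.1]{Mel} for a recent account. Third-order helicities modelled on Milnor's triple linking number have been defined for fields supported in suitable invariant domains \cite{LS,Kom}. Freedman and He \cite{FH} bounded the energy of every field by its asymptotic crossing number, which is an infimum over all diffeomorphisms, and estimated that number for fields with knotted or linked invariant tubes. For ergodic fields, the signature, $\tau$ and the Vassiliev invariants of long field lines all return functions of the helicity \cite{GG1,Ba1,BM}. More generally, every invariant with a sufficiently regular derivative is a function of the helicity \cite{Kud,EPT}.

Some invariants are known to be independent of the helicity. Among them are the trunkenness \cite{DR}, spectral invariants of fields of contact type \cite{CT}, and the Ruelle invariant and topological entropy. The last two were used in \cite{CCT} to answer, in the $C^1$ topology, a second question from \cite{AK}: whether orbits of the diffeomorphism group are dense in level sets of the helicity. A perturbation that is small only in energy is much rougher. It can create zeros, destroy invariant tubes and reconnect almost all field lines. As far as we know, no field of zero helicity on $S^3$ was known to have an energy bound that survives such perturbations.

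\subsection{Statement of the main result}
Call $B$ \emph{aperiodic} if its nonconstant closed orbits fill a set of measure zero. Zeros are allowed. By the Kupka--Smale theorem for volume-preserving flows \cite{Rob}, a $C^\infty$-generic field in $\X$ has only countably many closed orbits, so it is aperiodic. The parameter $\phi$ below has the dimension of a flux.

\begin{mthm}
There are functionals $H_\phi:\X\to\R$, $\phi>0$, and an absolute constant $C$ with the following properties.
\begin{enumerate}
\item[(i)] $H_\phi(g_*B)=\pm H_\phi(B)$ for every diffeomorphism $g$, according as $g$ preserves or reverses orientation. Two aperiodic fields have the same $H_\phi$ if their flows are conjugate by a homeomorphism that preserves volume and orientation.
\item[(ii)] $|H_\phi(B)|\le C\|B\|_{3/2}^2$, and $H_\phi(B)=0$ if $\phi>C\|B\|_{3/2}$.
\item[(iii)] At every aperiodic field, $H_\phi$ is continuous in the $L^{3/2}$ norm, and hence in the $L^2$ norm.
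\item[(iv)] $\lim_{\phi\to0}H_\phi(B)=H(B)$ for every $B\in\X$.
\item[(v)] For $\phi_1<\dots<\phi_r$, the map $(H,H_{\phi_1},\dots,H_{\phi_r})$ sends the set of aperiodic fields onto $\R^{r+1}$.
\end{enumerate}
\end{mthm}

By (i) and (ii), $E(B)\ge c\sup_\phi|H_\phi(B)|$ with an absolute $c>0$. By (iv), this contains Arnold's inequality up to the constant.

We compute two families of examples. On $S^3\subset\mathbb C^2$ let $\rho=|z_1|^2$ and let $\theta_1,\theta_2\in\R/\mathbb Z$ be the arguments. For $a,b>0$ and a smooth $f\ge0$ with $\int_0^1f=1$, let $B_{a,b}$ be the field with
\[
\beta=f(\rho)\,d\rho\wedge(a\,d\theta_1-b\,d\theta_2).
\]
Its helicity is $ab$. For a knot $K$ put $\nu_t(K)=\Upsilon_K(t)+t\,\tau(K)$.

\begin{thm}\label{thm:examples}
{\rm(a)} Let $a/b$ be irrational, and let $0=c_0<c_1<\cdots$ be the numbers $ia+jb$ with integers $i,j\ge0$. Then
\[
H_\phi(B_{a,b})=2\phi\,\max_{k\ge0}\,(c_k-k\phi).
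\]
{\rm(b)} Let $B$ be supported in a tube $D^2\times S^1$ around a knot $K$, and be a nonnegative multiple of the field tangent to the circles $\{x\}\times S^1$. If its flux $\Phi$ is at most $\phi/2$, then
\[
|H_\phi(B)-\phi^2\,\nu_{2\Phi/\phi}(K)|\le C\phi\Phi .
\]
\end{thm}

\no The $c_k$ are the ECH capacities of the ellipsoid $E(a,b)$ \cite{Hut}, so in (a) the hierarchy is their Legendre transform. In (b), take the zero framing and the torus knot $K=T(n,n+1)$ with $n$ large. Then any two field lines have linking number zero, and yet $H_{2\Phi}(B)\ne0$.

\begin{cor}\label{cor}
Let $3/2\le p<\infty$, and give $\X_h=\{B\in\X: H(B)=h\}$ the $L^p$ topology.
\begin{enumerate}
\item[(a)] On an open and dense subset of $\X_0$, the relaxed energy is locally bounded away from zero.
\item[(b)] For every $h$, every orbit of the group of orientation-preserving diffeomorphisms is nowhere dense in $\X_h$.
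\end{enumerate}
\end{cor}

These results answer Question \ref{q:AK} on $S^3$ as stated above, though not by the route through Milnor's invariants that \cite{AK,CKS} have in mind. By (i), all $H_\phi$ vanish on fields with a mirror symmetry, such as the symmetric Borromean field. We make no claim of continuity at fields that are not aperiodic.

The construction was suggested by the quasimorphisms of Gambaudo and Ghys \cite{GG2} and by the work of Feller and Krcatovich \cite{FK} on $\Upsilon$ of closed braids. Cutting torus links into pieces by band moves is an idea of Baader \cite{Ba2}, and the estimate of crossing numbers by $\|B\|_{3/2}$ is that of \cite{FH}. Part (iv) is an analogue of the volume formula for ECH capacities \cite{CHR}. The second half of (i) is an analogue of the theorem of Edtmair and Seyfaddini \cite{ES} on the helicity of fields without zeros.

\section{The nonlinear part of $\Upsilon$}\label{sec:upsilon}

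Links are oriented, and $|L|$, $\crs(L)$, $\br(L)$ denote the number of components, the crossing number and the bridge number. Band moves respect orientations. Throughout, $0<t\le1$, and $x\lesssim y$ means $x\le Cy$ for an absolute constant $C$. Floer homology is taken over $\mathbb F_2$. The \emph{torsion order} $\Ord(K)$ is the least $k$ such that $U^k$ annihilates the torsion of $HFK^-(K)$. We use four known facts.

\begin{enumerate}
\item[\bf(1)] \cite{OS,OSS} The invariants $\tau$ and $\Upsilon$ are additive under connected sum and change sign under mirroring, and $\Upsilon_K(t)=-t\tau(K)$ for small $t$. A cobordism of genus $g$ changes them by at most $g$ and $tg$. So if two knots differ by $m$ band moves, their values of $\nu_t$ differ by at most $tm$.
\item[\bf(2)] \cite{JMZ} The torsion order is unchanged by mirroring, $\Ord(K\#K')=\max\{\Ord K,\Ord K'\}$, and $\Ord(K)\le\br(K)-1$. If two knots differ by $m$ band moves, their torsion orders differ by at most $m$.
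\item[\bf(3)] \cite{Chen} For the cable $K_{p,q}$ and $0\le u\le2/p$,
\[
\bigl|\Upsilon_{K_{p,q}}(u)-\Upsilon_K(pu)+\tfrac12(p-1)qu\bigr|\le\tfrac12(p-1)u .
\]
Together with the resulting inequality for the slopes at $0$, this gives $|\nu_{t/p}(K_{p,q})-\nu_t(K)|\le t$.
\item[\bf(4)] \cite{OSS,BL} If $0=s_0<s_1<\cdots$ is the semigroup generated by coprime $p,q>0$, then $\nu_t(T(p,q))=\max_k(ts_k-2k)$. In particular $\nu_t(T(p,p+1))=\max_{i\ge0}\,(tpi-i(i+1))$, which differs from $t^2p^2/4$ by at most $tp/2$.
\end{enumerate}

The first lemma links the two invariants. Related comparisons of $\Upsilon$ with the braid index and the torsion order appear in \cite{FK,Him}.

\begin{lem}\label{lem:linear}
If $t(\Ord(K)+1)\le2$, then $\nu_t(K)=0$.
\end{lem}

\begin{proof}
Give a basis element of $CFK^\infty(K)$ of bifiltration $(i,j)$ the \emph{level} $(1-\frac t2)i+\frac t2j$. By \cite{Liv}, $-\Upsilon_K(t)/2$ is the least $s$ for which the generator of homology in grading $0$ is represented by a cycle whose terms all have level at most $s$. The column $\{i=k\}$ has homology $\mathbb F_2$, in grading $2k$. By the symmetry exchanging $i$ and $j$, the homologies of the subcomplexes $\{i=k,\ j\le j_0\}$, with the maps induced by inclusion, form the module $HFK^-(K)$. Hence a cycle in $\{i=k,\ j\le j_0\}$ that bounds in the column already bounds in $\{i=k,\ j\le j_0+\Ord(K)\}$.

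Take a generating cycle of level at most $s$, and let $k$ be the largest value of $i$ on its terms. If its part in column $k$ bounds in that column, we remove this part by adding a boundary as above. Each new term has $i\le k-1$, and its level exceeds that of some old term by at most $-(1-\frac t2)+\frac t2\Ord(K)\le0$. This step is possible whenever $k>0$. It cannot take us into $\{i<0\}$, which has no homology in grading $0$. So we reach a cycle whose part in column $0$ generates the homology of that column. That part has a term with $j\ge\tau(K)$. Thus $s\ge t\tau(K)/2$, that is, $\nu_t(K)\le0$. The same argument for the mirror image gives $\nu_t(K)\ge0$.
\end{proof}

A \emph{fusion} of a link $L$ is a knot obtained from it by $|L|-1$ band moves. Any two fusions differ by fewer than $2|L|$ band moves. Let $o(L)$ be the largest torsion order of a fusion, and let $\nu_t(L)$ be the value of $\nu_t$ on one chosen fusion. Both are $0$ for the empty link. If $m$ band moves turn $L$ into a split union $L_1\sqcup\dots\sqcup L_r$, then {\bf(1)} and {\bf(2)} give
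\begin{equation}\label{eq:split}
|o(L)-\max_io(L_i)|\lesssim m+|L|,\qquad
\Bigl|\nu_t(L)-\sum_i\nu_t(L_i)\Bigr|\lesssim t(m+|L|).
\end{equation}
Joining the components at their maxima shows that $o(L)\lesssim\br(L)$. Let $L^{(k)}$ be a $k$-fold parallel of $L$, with any framing. A cable of a fusion of $L$ is a fusion of $L^{(k)}$, so {\bf(3)} gives
\begin{equation}\label{eq:cable}
|\nu_{t/k}(L^{(k)})-\nu_t(L)|\lesssim t|L| .
\end{equation}

Let $T$ be a tangle in a ball $Q$, and let $\|T\|$ be its number of components, counting both arcs and circles. A system of disjoint arcs in $\partial Q$ that pairs incoming with outgoing endpoints turns $T$ into a link $\widehat T$, called a \emph{trivial closure}. The \emph{size} $s(T)$ is the supremum of $o(\widehat T)$ over all trivial closures. A trivial tangle has size $\lesssim\|T\|$, by the bridge number bound. Part (b) of the next lemma is close to a result of Eftekhary \cite{Eft}.

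\begin{lem}\label{lem:cut}
{\rm(a)} There is an absolute constant $C_0$ such that $T=L\cap Q$ satisfies $s(T)\le o(L)+C_0(\|T\|+|L|)$.

{\rm(b)} Let $L$ and $L'$ agree outside balls $Q_1,\dots,Q_r$ with disjoint interiors, and meet them in tangles $T_i$ and $T_i'$. Put $m=|L|+|L'|+\sum(\|T_i\|+\|T_i'\|)$. Let $X_i$ be any tangle of arcs outside $Q_i$ that closes up $T_i$. Then
\begin{gather*}
o(L)\le\max\{o(L'),s(T_1),\dots,s(T_r)\}+Cm,\\
|\nu_t(L)-\nu_t(L')|\le\sum_i|\nu_t(T_i\cup X_i)-\nu_t(T_i'\cup X_i)|+Ctm .
\end{gather*}
If all $T_i$ and $T'_i$ have size at most $2/t-1$, then $|\nu_t(L)-\nu_t(L')|\lesssim tm$.

{\rm(c)} If $T$ is a tangle in $D^2\times[0,k]$ and $T_i$ is its part in $D^2\times[i-1,i]$, then $s(T)\le\max_is(T_i)+C\sum_i\|T_i\|$.
\end{lem}

\begin{proof}
Band moves along the arcs of a trivial closure turn $L$ into the split union of $\widehat T$ and the link in which $T$ is replaced by those arcs. Now \eqref{eq:split} gives (a).

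For (b), shrink the balls slightly and do this in each of them, with the same arcs for $L$ and $L'$. We obtain $L_0\sqcup\bigsqcup\widehat T_i$ and $L_0\sqcup\bigsqcup\widehat T_i'$ with the same $L_0$. By \eqref{eq:split} the first inequality follows, and
\[
\nu_t(L)-\nu_t(L')=\sum_i\bigl(\nu_t(\widehat T_i)-\nu_t(\widehat T_i')\bigr)+O(tm).
\]
Applying this identity also to each pair $T_i\cup X_i$, $T'_i\cup X_i$ gives the second inequality. The last assertion follows from the identity and Lemma \ref{lem:linear}.

For (c), put $m=\sum\|T_i\|$. Close $T$ outside the cylinder by polygonal arcs with $O(m)$ edges in all, to get a link $L$. Replace each $T_i$ by polygonal arcs with two edges each, to get a link $L'$. Then $o(L')\lesssim\br(L')\lesssim m$. Now apply (b) and then (a).
\end{proof}

\begin{prop}\label{prop:crossing}
Every knot satisfies
\[
\Ord(K)\lesssim\sqrt{\crs(K)},\qquad|\nu_t(K)|\lesssim t^2\crs(K).
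\]
Every link satisfies $o(L)\lesssim\sqrt{\crs(L)}+|L|$ and $|\nu_t(L)|\lesssim t^2\crs(L)+t|L|$.
\end{prop}

\begin{proof}
A link with a diagram of $c$ crossings has a fusion with a diagram of at most $c$ crossings: smooth crossings between different components as long as there are any, and then take a connected sum. So it suffices to treat knots.

Let $K$ have a diagram with $c$ crossings, where $c$ exceeds a suitable absolute constant $c_*$. By the planar separator theorem \cite{LT}, the crossings split into two sets of at most $3c/4$ elements each, joined by $O(\sqrt c)$ edges. Consider a thin neighbourhood of the subgraph spanned by the first set. Its boundary circles meet the diagram in $O(\sqrt c)$ points, and each circle has algebraic intersection number zero with it. A band move along the arc between two consecutive points of opposite sign removes both points and creates no crossing. Repeating this splits the diagram. Hence $O(\sqrt c)$ band moves turn $K$ into $K_1\#K_2$, where $K_i$ has a diagram with $c_i\le3c/4$ crossings and $c_1+c_2\le c$. Therefore
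\[
\Ord(K)\le\max_i\Ord(K_i)+C\sqrt c,\qquad|\nu_t(K)|\le|\nu_t(K_1)|+|\nu_t(K_2)|+Ct\sqrt c .
\]
The first inequality gives $\Ord(K)\lesssim\sqrt c$ by induction. By Lemma \ref{lem:linear}, there is then an absolute $c'>0$ such that $\nu_t$ vanishes on knots with at most $c'/t^2$ crossings.

If $c'/t^2<c_*$, then $t\gtrsim1$, and the genus bound $|\nu_t(K)|\le tc$ suffices. Otherwise, split repeatedly until each piece has at most $c'/t^2$ crossings. When a piece with $n$ crossings is split, charge $Ct/\sqrt n$ to each of its crossings. The pieces containing a given crossing shrink geometrically, and those that are split have $n>c'/t^2$. So each crossing is charged $O(t^2)$ in all.
\end{proof}

\begin{lem}\label{lem:ribbon}
Let $\Sigma\subset S^3$ be an oriented surface made of discs and bands. Let $L\subset\Sigma$ be a link that meets the cocores of the bands in $m$ points, and let $L^+$ be its normal push-off. Then
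\[
|\nu_t(L)-\tfrac14t^2\lk(L,L^+)|\le C_\Sigma\,t\,(m+|L|).
\]
\end{lem}

\begin{proof}
By at most $m$ band moves along the cocores, we make all strands in each band run in the same direction. This does not change $[L]\in H_1(\Sigma)$, nor therefore $\lk(L,L^+)$. Isotope $\Sigma$ so that it projects to the plane by an orientation-preserving immersion whose only double points are crossings of bands. The crossings of $L$ then form a bounded number of rectangular blocks, in each of which $p$ parallel strands cross $q$ parallel strands. Moreover $\lk(L,L^+)$ is the writhe $\sum\pm pq$.

Euclid's algorithm tiles a $p\times q$ block by squares whose sides $p_i$ satisfy $\sum p_i\le p+q$. By $2p_i$ band moves along a circle around a square, we split off the torus link $T(p_i,\pm p_i)$. What is left at the end has no crossings, so it is an unlink. The link $T(p_i,p_i)$ has $T(p_i,p_i+1)$ as a fusion. So {\bf(4)} and \eqref{eq:split} finish the proof.
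\end{proof}

\section{Link models of a vector field}\label{sec:models}

Fix $\phi>0$. A \emph{weighted link} is a pair $(L,N)$ with an integer $N\ge2/\phi$. We think of each strand as carrying flux $1/N$, and define
\begin{equation}\label{eq:def}
H_\phi(L,N)=\phi^2\,\nu_t(L),\qquad t=\frac2{\phi N}.
\end{equation}

A \emph{decomposition} $\T$ is a finite, regular, piecewise smooth cell decomposition of $S^3$. We call its cells of dimension $1$, $2$ and $3$ its edges, faces and cells. If $L$ misses the edges and is transverse to the faces, put
\[
z(\sigma)=\frac{L\cdot\sigma}N,\qquad F=\frac1N\sum_Q\|L\cap Q\|,\qquad w=\frac1N\max_Q\bigl(s(L\cap Q)+\|L\cap Q\|\bigr),
\]
where $\sigma$ runs over the oriented faces and $Q$ over the cells. Thus $z$ is a cellular $2$-cocycle, and $NF$ counts the points of $L$ on faces together with the components of $L$ inside cells. The next lemma says that $z$ nearly determines $H_\phi(L,N)$.

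\begin{lem}\label{lem:compare}
There are an absolute $\eps_0>0$, and a constant $C_\T\ge1$ for each $\T$, with the following property. Let two weighted links have data $(z,F,w)$ and $(z',F',w')$, and put $\Delta=C_\T\max_\sigma|z(\sigma)-z'(\sigma)|$. If $w,w',\Delta\le\eps_0\phi$, then
\[
|H_\phi(L,N)-H_\phi(L',N')|\lesssim\phi\,(F+F'+\Delta).
\]
\end{lem}

\begin{proof}
We modify the two links in five steps. The tangles that we replace will always have size $\lesssim\eps_0\phi$ times the current weight. For small $\eps_0$ this is at most $2/t-1$, so the last assertion of Lemma \ref{lem:cut}(b) applies to them. By that lemma, \eqref{eq:split} and \eqref{eq:cable}, each step changes $H_\phi$ by $O(\phi(F+F'+\Delta))$.

First, replace the tangles of both links in all cells by trivial tangles.

Second, replace $L$ by an $N'$-fold parallel and $L'$ by an $N$-fold parallel, both with weight $M=NN'$. The cocycles are unchanged, and the tangles are still trivial.

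Third, since $H^2(S^3;\mathbb Z)=0$, the integral cocycle $M(z'-z)$ is the coboundary of an integral $1$-cochain $y$, which can be chosen to depend linearly on it. For each edge $e$, add to $L$ a family of $|y(e)|$ tiny meridian circles of $e$, suitably oriented. These circles form an unlink split from $L$. They add at most $M\Delta$ trivial arcs to the cells, if $C_\T$ is large enough. Now the two cocycles are equal.

Fourth, for each link and each face, join intersection points of opposite signs by disjoint arcs in the face until only one sign is left, and make band moves along these arcs. The new tangle in a cell $Q$ is contained in a trivial closure of the old, trivial, tangle $T$. By Lemma \ref{lem:cut}(a), its size is $\lesssim\|T\|$.

The two links now cross each face the same number of times and in the same direction. After an isotopy they agree near the $2$-skeleton. Fifth, replace the tangles of one by those of the other.
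\end{proof}

For a piecewise smooth surface $S$ write $\fl(S)=\int_S|B\cdot n|$, and let $\fl(\T)$ be this number for the union of the faces of $\T$. Let $z_B(\sigma)=\int_\sigma\beta$. We call $\T$ \emph{$(r,\eps)$-fine} for $B$ if each cell is identified with a cylinder $D^2\times[0,k]$, for some $k\ge1$, so that
\begin{itemize}
\item the \emph{pieces} $D^2\times[i-1,i]$ are piecewise smooth balls of diameter at most $r$, and
\item the values of $\fl$ on the boundaries of the pieces of that cell have sum at most $\eps$.
\end{itemize}
So a cell may be long, provided that it is very thin. A \emph{fine sequence} is a sequence of $(\eps_n,\eps_n)$-fine decompositions $\T_n$ with $\fl(\T_n)\le\eps_n\to0$.

\begin{prop}\label{prop:fine}
Every aperiodic field has a fine sequence.
\end{prop}

\begin{proof}
Fix $\eps>0$ and let $Z$ be the zero set of $B$. Take crystalline subdivisions of a smooth triangulation; their simplices have bounded shapes and mesh tending to $0$. Let $P$ be the union of the closed $3$-simplices $\Delta$ that meet $Z$. Since $\nabla B=0$ almost everywhere on $Z$,
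\[
\sum_{\Delta\subset P}\operatorname{area}(\partial\Delta)\sup_\Delta|B|\le C\sum_{\Delta\subset P}\operatorname{vol}(\Delta)\sup_\Delta|\nabla B|\longrightarrow C\int_Z|\nabla B|=0 .
\]
Fix a subdivision for which the mesh and this sum are less than $\eps$. On the union $R$ of the remaining simplices, $B$ does not vanish. By Thurston's jiggling lemma \cite{Thu}, after a further subdivision and a $C^1$-small perturbation, the small simplices in $R$ are in general position with respect to $B$. This means that in each of them the four barycentric coordinates have nowhere vanishing derivatives along $B$. Such a simplex is swept out by orbit segments that start on the disc formed by its entry faces and end on its exit faces. We keep the perturbed large simplices of $P$ as cells. Their faces have total flux $O(\eps)$.

Let $\Sigma$ be the union of the open faces of the small simplices in $R$, with the measure $\mu=|B\cdot n|$. The first return map of $\Sigma$ is invertible, preserves $\mu$ and is aperiodic. By Rokhlin's lemma, some set of measure less than $\eps$ meets almost every one of its orbits. Add to this set the faces in $\partial P$, and call the result $M$. Then $\mu(M)=O(\eps)$. Almost every point of $\Sigma\setminus M$ belongs to a finite maximal \emph{run} of consecutive returns outside $M$. The orbit segments spanned by the runs are disjoint and lie in $R$. The first and last points of the runs have measure at most $2\mu(M)$. So all of $\Sigma$, except for a set of measure $O(\eps)$, consists of interior points of runs.

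Choose finitely many disjoint compact sets of first points, on each of which the sequence of faces crossed by the run is constant, so that their runs contain all but measure $\eps$ of the interior points. The corresponding orbit segments remain disjoint and embedded when these sets are enlarged to small neighbourhoods. By Vitali's covering theorem, we can cover the compact sets, up to an arbitrarily small measure, by finitely many disjoint and arbitrarily small closed discs in these neighbourhoods. The orbit segments starting on the discs form disjoint tubes. The intermediate cross-sections of the tubes cover all of $\Sigma$ except for measure $O(\eps)$.

Take each tube as a cell, its pieces being its passages through simplices. If the discs are small enough, the boundaries of the pieces of any one tube have total flux less than $\eps$. In each small simplex, remove from the entry disc the discs through which tubes enter, and cut the rest into embedded discs by generic arcs. The orbit segments starting on each of these discs form a ball, which we take as a cell. After subdividing faces we have a decomposition. Each of its faces is tangent to $B$, or lies on a simplex of $P$, or lies in the part of $\Sigma$ not covered by intermediate cross-sections. Hence the decomposition is $(O(\eps),O(\eps))$-fine and has flux $O(\eps)$.
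\end{proof}

Let $\mathcal S$ be a countable family of compact, cooriented, piecewise smooth surfaces. A \emph{model} of $B$ \emph{adapted to} $\mathcal S$ is a sequence of weighted links $(L_j,N_j)$ with $N_j\to\infty$ and $|L_j|/N_j\to0$ that satisfies two conditions.
\begin{enumerate}
\item[(M1)] For $S\in\mathcal S$ and large $j$, the link $L_j$ is transverse to $S$, and
\[
L_j\cdot S/N_j\to\int_S\beta,\qquad\#(L_j\cap S)/N_j\to\fl(S).
\]
\item[(M2)] There is an increasing function $\omega$ with $\omega(r)\to0$ as $r\to0$, such that every ball $Q$ with $\partial Q\in\mathcal S$ satisfies
\[
\limsup_j s(L_j\cap Q)/N_j\le\omega(\diam Q)+C_0\fl(\partial Q).
\]
\end{enumerate}
A model is adapted to a decomposition if $\mathcal S$ contains the faces and the boundaries of all pieces. If the decomposition $\T$ is $(r,\eps)$-fine, then Lemma \ref{lem:cut}(c) shows that the data of such a model satisfy
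\begin{equation}\label{eq:data}
z\to z_B,\qquad F\to\fl(\T),\qquad\limsup w\le\omega(r)+C\eps .
\end{equation}
Write $U(x,r)$ for a round ball, and put $\omega_B(r)=\sup_x\|B\|_{L^{3/2}(U(x,3r))}$.

\begin{prop}\label{prop:model}
Let $B$ be aperiodic. For every $\mathcal S$ there is a model adapted to $\mathcal S$ with $\omega=C\omega_B$ and
\[
\limsup_j\crs(L_j)/N_j^2\lesssim\|B\|_{3/2}^2 .
\]
Suppose moreover that a volume-preserving homeomorphism $g$ conjugates the flow of $B$ to that of $B'\in\X$, and that $\mathcal S'$ is a second countable family. Then we can also arrange that $(g(L_j),N_j)$, after smoothing, is a model of $B'$ adapted to $\mathcal S'$.
\end{prop}

\begin{proof}
Add to $\mathcal S$ the boundaries of a countable dense family of round balls. We construct links satisfying (M1) and certain bounds on crossing numbers, and then deduce (M2). By a diagonal argument, it suffices to treat finitely many surfaces with a prescribed small error. Let $Y$ be the union of these surfaces, including the preimages under $g$ of those from $\mathcal S'$. It is a compact set of measure zero.

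\emph{The links.} Choose discs $D_1,D_2,\dots$ transverse to $B$, each in a small round ball $U_i$ disjoint from $Y$, such that the orbits through them cover $\{B\ne0\}\setminus Y$. Let $D_i'$ be the set of points of $D_i$ whose orbits miss the earlier discs. Fix large integers $n$ and $k$. Let $\mu$ be the flux measure on $D_1'\cup\dots\cup D_n'$, let $|\mu|$ be its mass, and let $V$ be the union of the orbits through these sets. For $x\in D_i'$, follow the orbit of $x$ until its $k$th return to $D_i$. Close it up by two geodesic segments through a random point of $U_i$, and call the result $\gamma_x$. By Kac's formula, the time measures of these orbit segments, integrated against $\mu$, give $k$ times the volume on $V$.

Let $L$ consist of $m$ independent curves $\gamma_x$, with $x$ distributed according to $\mu/|\mu|$, and let $N=\lceil km/|\mu|\rceil$. Since $B$ is aperiodic, $L$ is almost surely an embedded link. It has $|L|/N\le|\mu|/k$. The closing segments miss $Y$. By the law of large numbers, as $m\to\infty$ the signed and unsigned counts of $L\cap S$, divided by $N$, tend to the signed and unsigned fluxes through $S\cap V$. These tend to the fluxes through $S$ as $n\to\infty$, because an invariant null set carries no flux. So (M1) holds if we choose first $n$, then $k$, then $m$ large. As $g$ preserves volume and time, the same computation applies to $g(L)$ and the surfaces of $\mathcal S'$.

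\emph{Crossing numbers.} Use a stereographic projection with pole in $Y$. Let $X$ be the Euclidean field with the same fluxes as $B$. It is bounded and integrable, and $\|X\|_{3/2}=\|B\|_{3/2}$ by conformal invariance. The number of crossings between two curves, averaged over directions of projection, is $\lesssim\iint|x-y|^{-2}\,ds\,ds'$. For the orbit parts of two independent curves, the expectation of this integral is at most
\[
\frac{k^2}{|\mu|^2}\iint\frac{|X(x)|\,|X(y)|}{|x-y|^2}\,dx\,dy\lesssim\frac{k^2}{|\mu|^2}\,\|B\|_{3/2}^2,
\]
by the Hardy--Littlewood--Sobolev inequality. The closing segments are circular arcs of bounded length. Two of them cross at most four times, and $\int|X(y)|\,|x-y|^{-2}dy$ is bounded. So they contribute $O(k)$, with a constant independent of $k$. Finally, each $\gamma_x$ has a finite average number of self-crossings. We discard the curves for which this number exceeds a threshold, chosen so large that the expectations above change by less than the prescribed error. Self-crossings then contribute $O(m)$. By the law of large numbers, $\crs(L)/N^2\lesssim\|B\|_{3/2}^2$ up to the prescribed error.

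Now let $U$ be one of the round balls. Project so that $U$ is a half-space, and let $L_U$ be the union of $L\cap U$ and its reflection, the latter with reversed orientation. The same estimates, with one more threshold, give $\crs(L_U)/N^2\lesssim\|B\|^2_{L^{3/2}(U)}$ up to the prescribed error.

\emph{Condition {\rm(M2)}.} Let $Q$ have diameter $r\le\pi/3$ and let $x\in Q$. By averaging over the radius and using H\"older's inequality, we find a ball $U$ of the dense family with $Q\subset U\subset U(x,3r)$ and with $\fl(\partial U)\lesssim\omega_B(r)$, up to an arbitrarily small error. The link $L_U$ contains the tangle $L\cap Q$, and $|L_U|\le\#(L\cap\partial U)+2|L|$. So Proposition \ref{prop:crossing} and Lemma \ref{lem:cut}(a) give (M2) with $\omega=C\omega_B$. For larger $Q$, use $L$ in place of $L_U$.

The link $g(L)$ is tame, and near the surfaces of $\mathcal S'$ under consideration it consists of orbit segments of $B'$. So it can be smoothed by a small isotopy away from them. For a ball $Q'$ bounded by such a surface, the preceding paragraph applies to the tame ball $g^{-1}(Q')$. Its diameter tends to $0$ with that of $Q'$, which gives (M2) for $g(L)$.
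\end{proof}

\begin{prop}\label{prop:limit}
Let $B$ be aperiodic. For every model adapted to a fine sequence, the limit
\[
H_\phi(B):=\lim_jH_\phi(L_j,N_j)
\]
exists. It depends neither on the model nor on the fine sequence.
\end{prop}

\begin{proof}
Let two models, possibly equal, be adapted to $(\T_n)$. For large $n$, \eqref{eq:data} allows us to apply Lemma \ref{lem:compare} to any two sufficiently late terms of the two models. It gives
\[
\limsup_{j,j'\to\infty}|H_\phi(L_j,N_j)-H_\phi(L'_{j'},N'_{j'})|\lesssim\phi\,\fl(\T_n).
\]
The right side tends to $0$, so both limits exist and are equal. For two fine sequences, Proposition \ref{prop:model} provides a model adapted to both.
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

We begin with (i) and (ii) for aperiodic fields. A diffeomorphism $g$ carries fine sequences and models of $B$ to fine sequences and models of $g_*B$. It preserves link types or mirrors them, according to its effect on orientation. For a conjugacy $g$, apply the second part of Proposition \ref{prop:model} to fine sequences of the two fields. This proves (i).

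By \eqref{eq:def} and Proposition \ref{prop:crossing},
\[
|H_\phi(L,N)|\lesssim\crs(L)/N^2+\phi|L|/N,\qquad o(L)/N\lesssim\sqrt{\crs(L)}/N+|L|/N .
\]
Applied to the models of Proposition \ref{prop:model}, these inequalities and Lemma \ref{lem:linear} prove (ii).

For an arbitrary $B\in\X$, let $H^+_\phi(B)$ and $H^-_\phi(B)$ be the upper and lower limits of $H_\phi(B')$ as aperiodic fields $B'$ tend to $B$ in $L^{3/2}$. They are defined because aperiodic fields are dense, and they are finite by (ii). The following lemma computes them up to an error.

\begin{lem}\label{lem:stable}
There is an absolute $\eps_1>0$ with the following property. Let $B\in\X$, and let $\T$ be $(r,\eps)$-fine for $B$, where $\omega_B(r)+\eps\le\eps_1\phi$. Let $(L_j,N_j)$ be weighted links with $N_j\to\infty$ whose data satisfy $z\to z_B$, $w\le\eps_0\phi$ and $F\le F_0$. Then
\[
\limsup_j|H_\phi^\pm(B)-H_\phi(L_j,N_j)|\lesssim\phi\,(F_0+\fl(\T)).
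\]
\end{lem}

\begin{proof}
Let $B'$ be aperiodic with $\|B'-B\|_{3/2}\le\delta$. Then $\omega_{B'}\le\omega_B+\delta$. Let $Y$ be the union of the boundaries of all pieces of $\T$, and let $O$ be a neighbourhood of the identity in $SO(4)$. By Fubini's theorem, the mean of $\int_Y|g_*(B'-B)|$ over $g\in O$ is at most $C_{O,Y}\,\delta$. If $O$ is small, then $g_*B$ is uniformly close to $B$. Rotating $B'$ changes neither $H_\phi(B')$ nor $\omega_{B'}$. So we may assume that $\int_Y|B'-B|\le\delta'$, where $\delta'\to0$ with $\delta$.

Take a model of $B'$ from Proposition \ref{prop:model}, adapted to a fine sequence of $B'$ and to $\T$. If $\eps_1$ and $\delta$ are small, then by \eqref{eq:data} its late terms have $w\le\eps_0\phi$. Their cocycles are eventually within $2\delta'$ of those of $L_j$. Lemma \ref{lem:compare} now gives
\[
\limsup_j|H_\phi(B')-H_\phi(L_j,N_j)|\lesssim\phi\,(F_0+\fl(\T)+C_\T\delta').
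\]
Let $\delta\to0$.
\end{proof}

If $B$ is aperiodic, apply the lemma to the members $\T_n$ of a fine sequence and to a model adapted to it, and let $n\to\infty$. We obtain $H_\phi^+(B)=H^-_\phi(B)=H_\phi(B)$. We may therefore extend the definition to all of $\X$ by
\[
H_\phi=\tfrac12\,(H^+_\phi+H^-_\phi).
\]
Each $g_*$ is a homeomorphism of $\X$ in the $L^{3/2}$ norm, so (i) and (ii) hold on $\X$. The function $H^+_\phi$ is upper semicontinuous, $H^-_\phi$ is lower semicontinuous, and they agree at aperiodic fields. This proves (iii).

\medskip
Next we prove (iv). In this part, constants may depend on $B$. Identify $S^3$ with $\partial[-1,1]^4$ by radial projection. For $\ell$ a negative power of $2$, let $\mathcal C_\ell$ be the subdivision into cubes of side $\ell$. Each face has flux $O(\ell^2)$, and $\omega_B(r)=O(r^2)$. We use two scales. The coarse scale $\ell$ is fixed. The fine scale $\lambda<\ell$ is chosen so that $\lambda^2$ is comparable to a small fixed multiple of $\phi$.

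For large $N$, round the $1$-cochain $e\mapsto N\int_e\alpha$ of $\mathcal C_\lambda$ to integers and take its coboundary. Let $L$ cross each fine face the number of times that this cocycle prescribes, always in the same direction. Inside each fine cube, join the points by $O(N\lambda^2)$ polygonal arcs with two edges each. Then $z\to z_B$ and $F=O(1/\lambda)$. Also $w=O(\lambda^2)$, by Lemma \ref{lem:cut}(a) and the bridge number bound. So Lemma \ref{lem:stable} applies, and for large $N$
\begin{equation}\label{eq:weyl1}
H^\pm_\phi(B)=H_\phi(L,N)+O(\phi/\lambda).
\end{equation}

Thicken the dual graph $\Gamma$ of $\mathcal C_\ell$ to an oriented surface $\Sigma$. We do this so that $\Sigma$ meets each coarse face in a short segment and each coarse cube in a polyhedral disc. Up to similarity, these discs can be taken from a finite list that does not depend on $\ell$. An isotopy near the coarse faces moves the points of $L$ on these faces along straight lines onto the segments. It adds $O(N\ell^2)$ straight edges to the tangle in each coarse cube $Q$. Join the same points by disjoint, coherently oriented arcs in the discs $\Sigma\cap Q$. This gives a link $L_0\subset\Sigma$, which we can take to have $O(N\ell^2)$ straight edges in each $Q$.

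Close up the tangles $L\cap Q$ and $L_0\cap Q$ by the same polygonal tangle $X_Q$, again with $O(N\ell^2)$ edges. We claim that both closures have crossing number $O(N^2\ell^4)$. For $L_0$ this is clear. For $L$, project in a generic direction. The shadow of a fine cube meets the shadows of $O(\ell/\lambda)$ fine cubes of $Q$, and the shadow of a line meets those of $O(\ell^2/\lambda^2)$. So the number of crossings is at most a constant times
\[
(\ell/\lambda)^4(N\lambda^2)^2+(N\ell^2)(\ell/\lambda)^2(N\lambda^2)+(N\ell^2)^2=3N^2\ell^4 .
\]
There are $O(\ell^{-3})$ coarse cubes. Lemma \ref{lem:cut}(b), Proposition \ref{prop:crossing} and Lemma \ref{lem:ribbon} now give
\begin{equation}\label{eq:weyl2}
\begin{split}
H_\phi(L,N)&=H_\phi(L_0,N)+O(\ell)+O(\phi/\lambda),\\
|H_\phi(L_0,N)&-\lk(L_0,L_0^+)/N^2|\le C_\ell\,\phi .
\end{split}
\end{equation}
As $N\to\infty$, the class $[L_0]/N$ tends to the real cycle $\xi=\sum_e\xi_e\,e$ in $\Gamma$, where $\xi_e$ is the flux of $B$ through the face dual to $e$.

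\smallskip
\no{\bf Fact:} $\lk(\xi,\xi^+)=H(B)+O(\ell)$.

\smallskip
\no Since $\phi/\lambda=O(\sqrt\phi)$, the Fact together with \eqref{eq:weyl1} and \eqref{eq:weyl2} shows that $\limsup_{\phi\to0}|H^\pm_\phi(B)-H(B)|=O(\ell)$. As $\ell$ is arbitrary, (iv) follows.

\begin{proof}[Proof of the Fact]
The complement of $\Gamma$ retracts, cube by cube, onto the $1$-skeleton of $\mathcal C_\ell$. So, in this complement, the push-off of $\Gamma$ is homotopic to a map that sends each vertex $v$ to a corner $p(v)$ of its cube, and each edge $e$ to an edge path $\gamma_e$ in the two adjacent cubes. The paths have a bounded number of edges, because there are finitely many local models. A cycle in the $1$-skeleton bounds a cellular $2$-chain, so its linking number with $\xi$ is the integral of $\alpha$ over it. Hence
\[
\lk(\xi,\xi^+)=\sum_e\xi_e\int_{\gamma_e}\alpha .
\]
Let $u(v)$ be the integral of $\alpha$ along the segment from $v$ to $p(v)$. For $e=[v,v']$, Stokes' theorem gives $\int_{\gamma_e}\alpha=\int_e\alpha+u(v')-u(v)+O(\ell^2)$. The terms in $u$ cancel, because $\xi$ is a cycle. There are $O(\ell^{-3})$ edges and $\xi_e=O(\ell^2)$, so
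\[
\lk(\xi,\xi^+)=\sum_e\xi_e\int_e\alpha+O(\ell).
\]
The $O(\ell^{-2})$ edges that pass between facets of $[-1,1]^4$ contribute $O(\ell)$. The others form Riemann sums for $\int\alpha\wedge\beta$ over the eight facets, with error $O(\ell)$.
\end{proof}

For (v) we need the examples.

\begin{proof}[Proof of Theorem \ref{thm:examples}]
(a) The field $B_{a,b}$ is aperiodic. Let $p/q\to a/b$ in lowest terms. The orbits of $B_{a,aq/p}$ in $\{f>0,\ 0<\rho<1\}$ are regular fibres $T(p,q)$ of a Seifert fibration, and the flux measure on the space of these orbits has mass $a/p$. Choose $m$ of them independently according to this measure, with weight $N=\lceil mp/a\rceil$. The estimates in the proof of Proposition \ref{prop:model} apply to this link, and no closing segments are needed. So, if $m$ grows fast enough, these links form a model of $B_{a,b}$ adapted to any given fine sequence.

Each link is an $m$-fold parallel of $T(p,q)$, and $mt=2a/(\phi p)$ up to a factor tending to $1$. By \eqref{eq:cable} and {\bf(4)},
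\[
H_\phi(B_{a,b})=\lim\ 2\phi\max_k\Bigl(\frac{a\,s_k}p-k\phi\Bigr).
\]
For each $k$ we have $as_k/p\to c_k$. Counting lattice points in a triangle gives $s_k\le\sqrt{2(k+1)pq}+2k+1$, so the maximum is attained at bounded $k$. The formula follows.

(b) Choose $r$ with $\omega_B(r)\le\eps_1\phi/2$. Triangulate $D^2$, and take as cells the products of the triangles with the two halves of $S^1$. Complete this to a decomposition by a fine triangulation of the exterior. Each product cell is cut into pieces of diameter at most $r$ by a number of cross-sections that stays bounded as the triangles shrink. So Lemma \ref{lem:stable} applies when the triangles are small, and $\fl(\T)=2\Phi$. Over each triangle take as many circles $\{x\}\times S^1$ as the integer part of $N$ times its flux. The resulting link has trivial tangles and $F\le2\Phi$. It is a $k$-fold parallel of $K$ with $k\le N\Phi$ and $k/N\to\Phi$. Now apply Lemma \ref{lem:stable} and \eqref{eq:cable}.
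\end{proof}

Let $B$ and $B'$ be aperiodic fields supported in disjoint balls. The models of $B+B'$ built in Proposition \ref{prop:model} are split unions of models of $B$ and of $B'$. So \eqref{eq:split} gives
\begin{equation}\label{eq:add}
H_\phi(B+B')=H_\phi(B)+H_\phi(B'),
\end{equation}
and the same holds for $H$. From now on take $f$ with compact support in $(0,1)$. Then a diffeomorphism of either orientation moves $B_{a,b}$ into any given ball.

Since $c_1=\min(a,b)$ and $c_k\le kc_1$, Theorem \ref{thm:examples}(a) shows that $H_\phi(B_{a,b})$ is positive for $\phi<\min(a,b)$ and zero otherwise. Consider the fields $B_{a,\sqrt2a}$. For $a$ slightly larger than $\phi_i$, the invariant $H_{\phi_i}$ takes all small positive values, while $H_{\phi_j}=0$ for $j>i$. For $a\le\phi_1$, the helicity takes all small positive values, while every $H_{\phi_j}$ vanishes. By adding such fields and their mirror images in disjoint balls, we can prescribe in turn the values of $H_{\phi_r},\dots,H_{\phi_1}$ and $H$. This proves (v) and completes the proof of the Main Theorem.

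\begin{proof}[Proof of Corollary \ref{cor}]
We show that every $L^p$ neighbourhood of a field $B\in\X_h$ contains two aperiodic fields of $\X_h$ on which some $H_\phi$ takes different values.

Let $U$ be a small closed round ball. Let $\chi:S^3\to S^3$ be a smooth map that collapses $U$ to its centre, is a diffeomorphism from $S^3\setminus U$ onto the complement of the centre, and is the identity outside the ball of twice the radius. We can bound its derivative independently of the radius. Pulling back $\beta$ by $\chi$ preserves the helicity and aperiodicity, and makes the field vanish on $U$. If $U$ is small, it changes $B$ little in $L^p$.

Fix $U$ and apply this pull-back to an aperiodic field very close to $B$. Restore the helicity to $h$ by adding, inside $U$, a copy of $B_{a,\sqrt2a}$ or of its mirror image with $a$ small. This gives an aperiodic field $B_1\in\X_h$ near $B$. In the unused part of $U$, place a copy of $B_{a,\sqrt2a}$ and a mirror image of $B_{a/2,2\sqrt2a}$, for another small $a$. Adding them gives a second aperiodic field $B_2\in\X_h$ near $B$. For $\phi=a/2$, \eqref{eq:add} shows that $H_\phi(B_2)>H_\phi(B_1)$.

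At least one of the two values is nonzero. By (iii), $|H_\phi|$ is bounded away from zero near that field, and by (i) and (ii) so is the relaxed energy. This proves (a). By (i) and (iii), no orbit has both $B_1$ and $B_2$ in its closure. This proves (b).
\end{proof}

\end{document}
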